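\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{lmodern}

\title[Non-equatorial free boundary minimal balls]{Non-equatorial free boundary minimal balls in every dimension greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\begin{abstract}
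In this paper, we show that the uniqueness theorem of Nitsche and Fraser--Schoen for free boundary minimal disks fails in every dimension $n\ge3$. For $3\le n\le 6$, we construct free boundary minimal immersions of the $n$-ball into the Euclidean unit ball $\B^{n+2}$ with arbitrarily large volume. For every $n\ge4$, allowing higher codimension, we obtain embedded examples.
\end{abstract}

\maketitle

\section{Introduction}

In 1985, Nitsche \cite{Nitsche} proved that a minimal disk in the unit ball $\B^3$ which meets the boundary sphere orthogonally must be flat. This is the counterpart of Almgren's theorem \cite{Almgren} that minimal two-spheres in $\Sp^3$ are equators. Almgren's theorem extends neither to higher codimension, as the Veronese surface shows, nor to higher dimension, by the work of Hsiang \cite{Hsiang}. The ball turned out to be more rigid than the sphere, since Fraser and Schoen \cite{FS} found that Nitsche's theorem holds in all codimensions.

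\begin{theorem}[Nitsche, Fraser--Schoen]\label{thm.FS}
For every $k\ge1$, a free boundary minimal disk immersed in $\B^{2+k}$ is a flat equatorial disk.
\end{theorem}

Here, a minimal immersion $X$ of a compact manifold $M^n$ into the closed unit ball $\B^{n+k}$ is called \emph{free boundary} if it maps $\p M$ to the unit sphere and the outward unit conormal along $\p M$ equals $X$.

Theorem \ref{thm.FS} converts topological information into rigidity. For instance, Cavalcante, Mendes and Vit\'orio \cite{CMV} showed that pinching the second fundamental form of a free boundary submanifold forces its cohomology to vanish (see also \cite{BV} and \cite{ChenGe}). For minimal surfaces they deduce flatness from Theorem \ref{thm.FS}, whereas for $n\ge3$ their conclusions remain topological. This raises a basic question: must a free boundary minimal submanifold which is diffeomorphic to an $n$-ball be equatorial?

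For hypersurfaces, the answer is affirmative under additional assumptions. Wheeler and Wheeler \cite{WW} treated Killing graphs, and Santos \cite{Santos} recently treated the locally conformally flat case. In the other direction, the cones over Hsiang's spheres are topological balls, but they are singular. The closest earlier work that we know is due to Xu, Yang and Zhang \cite{XYZ}. By reduction to an ordinary differential equation, they found entire minimal graphs over $\R^4$ and $\R^6$, of codimension greater than two, which oscillate around cones of Lawson--Osserman type. Cutting such a graph at a radius where it is tangent to the position vector gives a non-equatorial embedded free boundary ball. This oscillation is confined to those two dimensions.

Our purpose is to answer the question negatively in every dimension $n\ge3$. In low dimensions, codimension two is enough.

\begin{theorem}\label{thm.codim2}
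Let $3\le n\le6$. There is a sequence of smooth free boundary minimal immersions of the closed $n$-ball into $\B^{n+2}$ whose volumes tend to infinity. In particular, $\B^5$ contains infinitely many non-congruent immersed free boundary minimal $3$-balls.
\end{theorem}

If the codimension is allowed to grow, we obtain embedded examples.

\begin{theorem}\label{thm.embedded}
Let $n\ge4$ and $\Lambda>0$. For some $k$, there is a smooth embedded free boundary minimal submanifold of $\B^{n+k}$ which is diffeomorphic to the closed $n$-ball and has volume greater than $\Lambda$.
\end{theorem}

\begin{corollary}\label{cor}
The equatorial ball is the only immersed free boundary minimal $n$-ball in $\B^{n+k}$ for all $k$ if and only if $n\le2$.
\end{corollary}

Both theorems come from one construction, which produces balls out of hypersurfaces of other topological types. Let $d,m\ge1$ and $n=d+m+1$. We say that a compact connected embedded free boundary minimal hypersurface $N^n$ in $\B^{n+1}\subset\R^d\times\R^{m+2}$ is \emph{admissible} if it is invariant under $O(d)\times O(m+2)$ and disjoint from $\R^d\times\{0\}$. The critical catenoid is an example, with $d=1$. We say that the degree $\ell\ge0$ is \emph{resonant} for $N$ if the Jacobi equation
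$$
\Delta u+\|A\|^2u=0\ \mbox{ on }N,\qquad \p_\eta u=u\ \mbox{ on }\p N,
$$
where $\eta$ is the outward conormal, has a nonzero $O(d)$-invariant solution whose restriction to each $O(m+2)$-orbit is a spherical harmonic of degree $\ell$.

\begin{theorem}\label{thm.main}
Let $N$ be admissible, and assume one of the following conditions:
\begin{enumerate}
\item[\rm(a)] no degree is resonant for $N$;
\item[\rm(b)] $m\ge5$ and the degree zero is not resonant for $N$.
\end{enumerate}
Let $\kappa$ be a sufficiently large integer, and let $k$ be the dimension of the space of spherical harmonics of degree $\kappa$ on $\Sp^m$. Then there is a smooth free boundary minimal immersion of the closed $n$-ball into $\B^{n+k}$ with volume
$$
(1+o(1))\,m^{-m/2}\kappa^m|N|\qquad\mbox{as }\kappa\to\infty.
$$
If $m\ge2$ and $\kappa$ is odd, it is an embedding.
\end{theorem}

To prove this theorem, we start from maps of the unit ball of $\R^d\times\R^{m+1}$ of the form
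$$
(y,x)\longmapsto\big(y,\ x\cos\vp,\ |x|\sin\vp\,\Psi(x/|x|)\big),\qquad \vp=\vp(y,|x|),
$$
where $\Psi$ is the standard immersion of $\Sp^m$ by harmonics of degree $\kappa$. The constants $\vp=0$ and $\vp=\pi$ both give the equatorial ball. We join them by a thin transition layer placed along the profile of $N$. For large $\kappa$ the layer carries almost all of the volume, and its equation approaches that of $N$. Condition (b) lets us use the critical catenoid in all large dimensions without knowing whether it is nondegenerate: the construction itself moves the resonant eigenvalues by much more than the error it creates.

Maps of this form are in the tradition of \cite{Lawson}, \cite{LO} and \cite{XYZ}, and the reduction to a weighted problem follows \cite{HL}. Placing a transition layer along a minimal hypersurface is a familiar idea for the Allen--Cahn equation; see Pacard and Ritor\'e \cite{PR}.

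The construction says nothing about codimension one, and for $m=1$ the examples have self-intersections. Thus the following remains unsettled.\\

{\bf Open questions:} {\it Is there a non-equatorial free boundary minimal $n$-ball in $\B^{n+1}$ for some $n\ge3$? Is there a non-equatorial embedded free boundary minimal $3$-ball in some codimension?}

\section{Preliminaries}

Fix an admissible hypersurface $N$. All functions and hypersurfaces below are $O(d)$-invariant; for $d=1$ this means even in $y$. We write $f\lesssim g$ if $f\le cg$ for a constant $c$ independent of $\kappa$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

In a Riemannian manifold with density $e^F$, a hypersurface with unit normal $\nu$ is stationary for the weighted volume when its weighted mean curvature $\Hc=\diver\nu+\langle\nabla F,\nu\rangle$ vanishes. Under a variation with velocity $w\nu+Z$, where $Z$ is tangent, the derivative of $\Hc$ is $-Lw+Z\Hc$, where
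\begin{equation}\label{eq.jacobi}
L=\Delta+\langle\nabla F,\nabla\,\cdot\,\rangle+\|A\|^2+\operatorname{Ric}(\nu,\nu)-\nabla^2F(\nu,\nu).
\end{equation}

Let $\Psi:\Sp^m\to\Sp^{k-1}\subset\R^k$ be the map given by a suitably scaled orthonormal basis of the spherical harmonics of degree $\kappa$ (see \cite{dCW}). It satisfies
$$
\Delta\Psi=-m\e^{-2}\Psi,\qquad \Psi^*g_{\Sp^{k-1}}=\e^{-2}g_{\Sp^m},\qquad\mbox{where }\ \e^2=\frac{m}{\kappa(\kappa+m-1)}.
$$
If $m=1$, then $k=2$. If $m\ge2$, then $|\langle\Psi(\theta),\Psi(\theta')\rangle|<1$ unless $\theta'=\pm\theta$, since this inner product is the normalized Gegenbauer polynomial evaluated at $\langle\theta,\theta'\rangle$. We always assume that $\e$ is small.

Consider
$$
D=\{(y,\rho)\in\R^d\times(0,\infty):|y|^2+\rho^2\le1\},\qquad h=\rho^{-2}(dy^2+d\rho^2).
$$
This is a half-space of hyperbolic space, and its boundary $\p D=\{|y|^2+\rho^2=1\}$ is totally geodesic. The derivatives of $\log\rho$ of each positive order are bounded with respect to $h$. We give $D\times\R$ the metric $h+d\vp^2$ and the density
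$$
\rho^ns^m,\qquad\mbox{where }\ s=s(\vp)=\sqrt{\sin^2\vp+\e^2\cos^2\vp}\in[\e,1].
$$
The weighted volume of hypersurfaces is denoted by $\mu$.

\begin{lemma}[Reduction]\label{lem.reduction}
Let $S\subset D\times\R$ be an immersed hypersurface with $\Hc=0$ which meets $\p D\times\R$ orthogonally along $\p S$. Then
\begin{equation}\label{eq.X}
X:S\times\Sp^m\to\B^{n+k},\qquad X=\big(y,\ \rho\cos\vp\,\theta,\ \rho\sin\vp\,\Psi(\theta)\big),
\end{equation}
is a minimal immersion which satisfies the free boundary condition and has volume $|\Sp^m|\e^{-m}\mu(S)$.
\end{lemma}

\begin{proof}
For any hypersurface $S$, the metric induced by $X$ is the warped product $\rho^2(g_S+\e^{-2}s^2g_{\Sp^m})$. This gives the volume. Since $\theta$ and $\Psi$ are eigenfunctions on $\Sp^m$, it also shows that $\Delta X=(a_1,a_2\theta,a_3\Psi(\theta))$, with $a_1,a_2,a_3$ depending only on the point of $S$. The product of this field with a compactly supported function on $S$ is the velocity of a deformation of $X$ induced by a deformation of $S$. Hence $\Hc=0$ implies $\Delta X=0$. Finally, $|X|^2=|y|^2+\rho^2$, and along $\p S$ the vector $(y,\rho,0)$ is tangent to $S$ and is mapped to $X$.
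\end{proof}

The \emph{profile} of $N$ is the compact hypersurface $C=\{(y,|x|):(y,x)\in N\}$ of $D$. It meets $\p D$ orthogonally and separates $D$ into two components. We call \emph{inner} the one which contains all points with small $\rho$. Let $t$ be the signed $h$-distance to $C$, negative on the inner side. As $\p D$ is totally geodesic, for some $t_0>0$ a neighborhood of $C$ is isometric to
$$
\big([-4t_0,4t_0]\times C,\ dt^2+g_t\big),
$$
and the conormal direction of $\p C$ is the same for all the metrics $g_t$. We denote points of $C$ by $\sigma$ and put
$$
e=\p_t\log(\rho^n\,d\mathrm{vol}_{g_t}),\qquad V_t=-\p_te,\qquad \Delta_t=\rho^{-n}\diver_{g_t}(\rho^n\nabla\,\cdot\,).
$$
The Euclidean metric on $\B^{n+1}\setminus(\R^d\times\{0\})$ is $\rho^2(h+g_{\Sp^{m+1}})$. Thus $N=C\times\Sp^{m+1}$ is stationary for the density $\rho^n$, which means that $e=0$ at $t=0$. Define
$$
\Jc=\Delta_0+V_0,\qquad L_0=\p_\vp^2+m\cot\vp\,\p_\vp+\Jc,
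$$
with the Neumann condition on $\p C$. Let $P_\ell$ be the Gegenbauer polynomial $C_\ell^{m/2}$, so that $P_\ell(\cos\vp)$ is the zonal harmonic of degree $\ell$ on $\Sp^{m+1}$.

\begin{lemma}[Limit operator]\label{lem.limit}
The degree $\ell$ is resonant if and only if $\ell(\ell+m)$ is an eigenvalue of $\Jc$. Every bounded solution of $L_0w=0$ on $(0,\pi)\times C$ with the Neumann condition is a finite sum $\sum_\ell P_\ell(\cos\vp)\xi_\ell(\sigma)$, where $\Jc\xi_\ell=\ell(\ell+m)\xi_\ell$.
\end{lemma}

\begin{proof}
The operator \eqref{eq.jacobi} of $C\times\Sp^{m+1}$ is $\Delta_{\Sp^{m+1}}+\Jc$. A normal displacement $w$ in the product metric is a Euclidean displacement $u=\rho w$. Since $\p_\eta\rho=\rho$ on $\p N$, the condition $\p_\eta u=u$ becomes the Neumann condition for $w$. This proves the first assertion.

For the second, expand $w$ in eigenfunctions of $\Jc$. The coefficient of an eigenfunction with eigenvalue $\lambda$ is a bounded solution of $f''+m\cot\vp\,f'+\lambda f=0$. The solutions of this equation which are singular at an endpoint are unbounded, so $f$ is zero or a zonal harmonic. Only finitely many eigenvalues of $\Jc$ are nonnegative.
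\end{proof}

The transition layer is modelled on the unit speed curve $\gamma(\tau)=(t(\tau),\vp(\tau))$ given by
$$
t'=p:=(\e/s)^m,\qquad \vp'=q:=\sqrt{1-p^2},\qquad \gamma(0)=(0,\pi/2).
$$
It is symmetric about $\gamma(0)$, and it is the graph of an increasing function of $t\in\R$ with limits $0$ and $\pi$. Put
$$
a=m\frac{s_\vp}{s}=m\cot\vp\Big(1-\frac{\e^2}{s^2}\Big),\qquad U=p^2(a^2-a_\vp),\qquad L_\gamma=\p_\tau^2+aq\,\p_\tau+U.
$$

\begin{lemma}[Transition curve]\label{lem.curve}
The following assertions hold along $\gamma$.
\begin{enumerate}
\item[\rm(i)] $q\asymp s^{-1}\sin\vp$, $p'=-apq$ and $q'=ap^2$. For each $j$, we have $|\p_\tau^jp|\lesssim ps^{-j}$ and $|\p_\tau^jq|\lesssim qs^{-j}$.
\item[\rm(ii)] $|t|\lesssim\e\log(2/\sin\vp)$, and $|t|\gtrsim\e$ where $\sin\vp\le\e$. Moreover, $q|t|\lesssim\e^ms^{1-m}$ if $m\ge2$, and $q|t|\lesssim\e|\log\e|$ if $m=1$.
\item[\rm(iii)] $|s^2U+m|\lesssim q^2+\e^2$, and $L_\gamma(qf)=(s^mq)^{-1}(s^mq^2f')'$ for every function $f$.
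\end{enumerate}
\end{lemma}

\begin{proof}
We have $q^2\asymp1-\e^2/s^2=(1-\e^2)s^{-2}\sin^2\vp$, and the formulas for $p'$ and $q'$ follow by differentiation. Since $|a|\lesssim q/s$, $|\p_\vp^ja|\lesssim s^{-1-j}$ and $\p_\tau=q\p_\vp$, induction gives the rest of (i).

For (ii), we may suppose $\vp\le\pi/2$. Then $dt/d\vp=p/q$ is comparable to $(\e/\vp)^m$ for $\vp\ge\e$ and to $\e/\vp$ for $\vp\le\e$. It suffices to integrate.

The estimate in (iii) follows from $s^2a^2\lesssim q^2$ and $|s^2a_\vp-m(1-\e^2)\cos2\vp|\lesssim q^2$. Finally, $q''=(a_\vp-2a^2)p^2q$ gives $L_\gamma q=0$, and this implies the identity.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}

By Lemma \ref{lem.curve}, for $|t|\ge t_0$ the function whose graph is $\gamma$ differs from $0$ or $\pi$ by an amount which is exponentially small in $1/\e$, and so are its derivatives. We cut off this difference on $2t_0\le|t|\le3t_0$, regard the result as a function on a neighborhood of $C$, and extend it by $0$ on the inner side and by $\pi$ on the outer side. Its graph over $D$ is our approximate solution $S$. It meets $\p D\times\R$ orthogonally.

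On the \emph{collar} $\{|t|\le2t_0\}$ we have $S=\gamma\times C$, with metric $d\tau^2+g_t$ and normal $\nu=q\p_t-p\p_\vp$. The curvature $ap$ of $\gamma$ cancels the normal derivative of $m\log s$. Therefore the weighted mean curvature of $S$ and its operator \eqref{eq.jacobi} are
\begin{equation}\label{eq.collar}
\Hc_0=q\,e,\qquad L=L_\gamma+p\,e\,\p_\tau+\Delta_t+q^2V_t .
\end{equation}
Outside $\{|t|\le t_0\}$, up to exponentially small errors supported in $\{|t|\le3t_0\}$, we have
\begin{equation}\label{eq.far}
\Hc_0=0,\qquad L=\Delta_h+n\langle\nabla\log\rho,\nabla\,\cdot\,\rangle-m(\e^{-2}-1).
\end{equation}

The natural length scale on $S$ is $s$. Fix $\alpha=1/10$. For $z\in S$, let $|u|_j(z)$ be the $C^{j,\alpha}$ norm of $u$ on the ball of radius $s(z)/2$ about $z$, computed in the metric $s(z)^{-2}g_S$. In this section, $u=O(f)$ means $|u|_0\lesssim f$. By Lemma \ref{lem.curve}(i), the geometry of these rescaled balls and the coefficients of $s^2L$ on them are uniformly bounded, so the Schauder estimates hold with uniform constants. Let $\Xc$ and $\Yc$ be the spaces defined by the norms
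$$
\|w\|_{\Xc}=\sup_S\rho^{-2}|w|_2,\qquad \|g\|_{\Yc}=\sup_S\rho^{-2}s^{3/2}|g|_0,
$$
where the elements of $\Xc$ satisfy the Neumann condition on $\p S$. We also put
$$
\|g\|_*=\|g\|_{\Yc}\ \mbox{ in case (a)},\qquad
\|g\|_*=\|g\|_{\Yc}+\e^{-2}\int_{\{\sin\vp\ge\e\}}|g|\,d\mu\ \mbox{ in case (b)}.
$$

\begin{claim}\label{claim.barrier}
There is $s_0>0$, independent of $\e$, such that
\begin{equation}\label{eq.apriori}
\|w\|_{\Xc}\lesssim\|Lw\|_{\Yc}+\sup_{\{s\ge s_0\}}|w|\qquad\mbox{for all }w\in\Xc.
\end{equation}
Moreover, $L:\Xc\to\Yc$ is Fredholm of index zero.
\end{claim}

For $\tau\le0$, define $f\ge1$ by
$$
f(0)=1,\qquad f'(\tau)=-\frac{1}{s^mq^2}\int_{-\infty}^\tau s^{m-3/2}q^2\,d\tau .
$$
Extend $f$ evenly and smooth it near $\tau=0$. The integral equals $\int_0^\vp s^{m-3/2}q\,d\vp$. Considering $\vp\le\e$ and $\vp\ge\e$ separately, we see that it is $\lesssim s^{m-1/2}q^2$. Hence
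$$
|f'|\lesssim s^{-1/2},\qquad f\lesssim1+\e^{1/2}\log_+(\e/\sin\vp),\qquad qf\lesssim1,\qquad|(qf)'|\lesssim s^{-1}.
$$
By Lemma \ref{lem.curve}(iii), $L_\gamma(qf)=-qs^{-3/2}$ where $s\le1/2$.

Let $\chi=\chi(t)$ be a cutoff function supported in the collar and equal to $1$ for $|t|\le t_0$. For a constant $K\ge1$, define
$$
B_j=K\chi qf+\e^{1/2}\rho^j,\qquad j=0,2.
$$
On $\{|t|\le t_0,\ s\le1/2\}$, formula \eqref{eq.collar} gives
$$
LB_j\le-Kqs^{-3/2}+\e^{1/2}U\rho^j+c_1Ks^{-1}.
$$
By Lemma \ref{lem.curve}(iii), there is $q_0>0$ such that $U\le-s^{-2}/2$ and $s\asymp\e$ where $q\le q_0$. Everywhere, $\e^{1/2}U\lesssim s^{-3/2}$. We choose first $K$ large and then $s_0$ small, and we use \eqref{eq.far} outside $\{|t|\le t_0\}$, where $\chi qf$ is exponentially small. The result is
\begin{equation}\label{eq.super}
LB_j\le-c\,\rho^js^{-3/2}\qquad\mbox{on }\{s\le s_0\},
\end{equation}
with $c>0$ independent of $\e$. Also, $B_2\lesssim\rho^2$ on $S$ and $B_2\gtrsim1$ on $\{s=s_0\}$. On $\p S$, the outward conormal derivative of $B_0$ vanishes and that of $B_2$ is nonnegative.

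Let $\Lambda$ be a large fixed multiple of the right hand side of \eqref{eq.apriori}. Then $\pm w-\Lambda B_2$ is a subsolution on $\{s\le s_0\}$ and is nonpositive on $\{s=s_0\}$. Its quotient by $B_0$ tends to zero as $\rho\to0$. By \eqref{eq.super}, the maximum principle and the Hopf lemma, this quotient has no positive maximum. Thus $|w|\lesssim\Lambda\rho^2$, and the Schauder estimates give \eqref{eq.apriori}.

Finally, choose a compactly supported function $W\ge0$ so large that \eqref{eq.super} holds on all of $S$ with $L-W$ in place of $L$. The argument above shows that $L-W:\Xc\to\Yc$ is injective. It is onto, because multiples of $\pm B_2$ are super- and subsolutions for any right hand side in $\Yc$. Multiplication by $W$ is a compact operator, so $L$ has index zero.

\begin{claim}\label{claim.inverse}
For small $\e$, the operator $L:\Xc\to\Yc$ is invertible and $\|w\|_{\Xc}\lesssim\|Lw\|_*$.
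\end{claim}

It suffices to prove the estimate. If it fails, then along a sequence $\e\to0$ there are functions $w$ with $\|w\|_{\Xc}=1$ and $\|Lw\|_*\to0$. Use $(\vp,\sigma)$ as coordinates on the collar. On compact subsets of $(0,\pi)\times C$ we have $t\to0$, $p\to0$ and $L\to L_0$. Hence a subsequence of the functions $w$ converges locally in $C^2$ to a bounded solution of $L_0w_\infty=0$ with the Neumann condition. By \eqref{eq.apriori}, $w_\infty\ne0$. In case (a), this contradicts Lemma \ref{lem.limit}.

In case (b), write $w_\infty=\sum P_\ell(\cos\vp)\xi_\ell$ and fix $\ell$ with $\xi_\ell\ne0$. By assumption, $\ell\ge1$. Let
$$
\Xi=\zeta(\e^{-1}\sin\vp)\,P_\ell(\cos\vp)\,\xi_\ell(\sigma),
$$
where $\zeta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. On $\{\sin\vp\ge2\e\}$, the formula for $a$ and \eqref{eq.collar} give
$$
\big|L\Xi-m\e^2s^{-2}\cos\vp\,P_\ell'(\cos\vp)\,\xi_\ell\big|\lesssim|t|+p^2s^{-2}.
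$$
The $\mu$-integral of the right hand side is $\lesssim\e^{m-1}$. The set $\{\e\le\sin\vp\le2\e\}$ has $\mu$-measure $\lesssim\e^{m+1}$, and there $|L\Xi|\l<br>esssim\e^{-2}$. Both errors are $o(\e^2)$. Since $L$ is symmetric with respect to $\mu$, and the functions $\xi_\ell$ are orthogonal for distinct $\ell$, dominated convergence yields
\begin{equation}\label{eq.shift}
\e^{-2}\int_S\Xi\,Lw\,d\mu\longrightarrow m\int_C\xi_\ell^2\rho^n\int_{-1}^1xP_\ell'(x)P_\ell(x)(1-x^2)^{\frac{m-3}{2}}dx .
\end{equation}
The left hand side tends to zero by the definition of $\|\cdot\|_*$. On the other hand, with $\lambda=m/2>1$, we have the classical identities
\begin{gather*}
xP_j'=jP_j+P_{j-1}',\qquad P_{j+1}'-P_{j-1}'=2(j+\lambda)P_j,\\
(\lambda-1)(P_j-P_{j-2})=(j+\lambda-1)C_j^{\lambda-1}.
\end{gather*}
They show that $P_\ell$ and $xP_\ell'$ are nonnegative combinations of the polynomials $C_j^{\lambda-1}$, and that in both the coefficient of $C_\ell^{\lambda-1}$ is positive. These polynomials are orthogonal for the weight $(1-x^2)^{(m-3)/2}$. So the right hand side of \eqref{eq.shift} is positive, which is a contradiction.

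\medskip

We now perturb $S$. When $m=1$, the layer must first be translated by an amount comparable to its thickness. In that case we are under condition (a). The function
$$
Q=\frac12\log\frac{1-\cos\vp+\e^2}{1+\cos\vp+\e^2}
$$
is smooth on $\Sp^2$, and its $C^{0,\alpha}$ norm is $\lesssim\e^{-\alpha}$. By Lemma \ref{lem.limit}, the Neumann problem $L_0G=-V_0Q$ has a zonal solution on the compact manifold $\Sp^2\times C$, and $\|G\|_{C^{2,\alpha}}\lesssim\e^{-\alpha}$. Define a function on $S$ by
$$
v=\e\,\chi(t)\,G(\vp,\sigma)\ \mbox{ if }m=1,\qquad v=0\ \mbox{ if }m\ge2.
$$
Then $v$, $\nabla v$ and $s\nabla^2v$ are $O(\e^{1-\alpha})$.

For $w\in\Xc$, let $S_w$ be obtained from the normal exponential graph of $w$ over $S$ by adding $v$ to the coordinate $t$. On the collar, it is parametrized by
$$
(\tau,\sigma)\longmapsto(t+v+qw,\ \sigma,\ \vp-pw).
$$
For $|t|\le4t_0$ the same formula holds with the cut off curve in place of $\gamma$, and beyond $|t|=3t_0$ we have a vertical graph over $D$. Since $v$ and $w$ satisfy the Neumann condition, $S_w$ meets $\p D\times\R$ orthogonally. Let $\Hc(w)$ be its weighted mean curvature, viewed as a function on $S$.

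The quantity $s\Hc(w)$ is a smooth function of the point and of the variables
$$
v,\quad\nabla v,\quad s\nabla^2v,\quad s^{-1}w,\quad\nabla w,\quad s\nabla^2w .
$$
When these variables are smaller than a fixed constant, its derivatives are bounded independently of $\e$, those in the point being taken at scale $s$. It is important that $v$, rather than $s^{-1}v$, appears here. The reason is that the undifferentiated $v$ enters only through $g_t$ and $\rho$, which do not depend on $\e$. By Taylor's formula,
\begin{equation}\label{eq.H0}
\Hc(0)=\Hc_0-L(qv)+pv\,\p_\tau\Hc_0+O(\e^{2-2\alpha}s^{-1})\qquad\mbox{if }m=1,
\end{equation}
with remainder supported in the collar, while $\Hc(0)=\Hc_0$ if $m\ge2$. Moreover, $\Hc(w)=\Hc(0)-Lw+R(w)$, where $R(0)=0$ and
\begin{equation}\label{eq.R}
|R(w)-R(\tilde w)|_0\lesssim s^{-2}\big(\e^{1-\alpha}+s^{-1}|w|_2+s^{-1}|\tilde w|_2\big)\,|w-\tilde w|_2 .
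\end{equation}
The term $\e^{1-\alpha}$ is present only for $m=1$.

\begin{claim}\label{claim.error}
$\|\Hc(0)\|_*\lesssim\e^{9/5}$ in case {\rm(a)}, and $\|\Hc(0)\|_*\lesssim\e^{5/2}$ in case {\rm(b)}.
\end{claim}

Suppose first that $m\ge2$. As $e$ vanishes at $t=0$, Lemma \ref{lem.curve} gives $\Hc_0=O(\e^ms^{1-m})$. Hence $\|\Hc_0\|_{\Yc}$ is $\lesssim\e^2$ for $m=2$ and $\lesssim\e^{5/2}$ for $m\ge3$. The additional term in case (b) is $\lesssim\e^{m-2}\le\e^3$.

Now let $m=1$. Outside $\{|t|\le t_0\}$, the first three terms of \eqref{eq.H0} are exponentially small, so we may suppose that $\chi=1$. In this case,
$$
sq=\sqrt{1-\e^2}\,\sin\vp,\qquad t=\frac{\e}{\sqrt{1-\e^2}}\log\tan\frac\vp2,
$$
and therefore $q(t-\e Q)=O(\e^{3-\alpha}s^{-2})$. By Lemma \ref{lem.curve}(iii),
$$
L_\gamma(qv)=\frac{q}{\sin\vp}\,\p_\vp(q^2\sin\vp\,v_\vp)=q\big(\Delta_{\Sp^2}v-p^2\Delta_{\Sp^2}v-(p^2)_\vp v_\vp\big).
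$$
Since $G_\vp$ vanishes at the poles, $v_\vp=O(\e^{1-\alpha}s)$. So the last two terms are $O(\e^{3-\alpha}s^{-2})$. Using $q|t|\lesssim\e^{1-\alpha}$ in the other terms of \eqref{eq.collar}, we obtain
$$
L(qv)=qL_0v+O\big(\e^{3-\alpha}s^{-2}+\e^{2-2\alpha}s^{-1}\big),\qquad\mbox{where }\ L_0v=-\e V_0Q.
$$
In addition, $\Hc_0=-qV_0t+O(\e^{2-2\alpha})$ and $pv\,\p_\tau\Hc_0=O(\e^{2-2\alpha}s^{-1})$. The leading terms in \eqref{eq.H0} thus combine into $-V_0\,q(t-\e Q)$, and
$$
\Hc(0)=O\big(\e^{3-\alpha}s^{-2}+\e^{2-2\alpha}s^{-1}\big).
$$
As $2-2\alpha=9/5$, the claim follows.

\begin{claim}\label{claim.solution}
For small $\e$, there is $w\in\Xc$ with $\Hc(w)=0$ and $\|w\|_{\Xc}\le\e^{7/4}$.
\end{claim}

We look for a fixed point of $w\mapsto L^{-1}(\Hc(0)+R(w))$ in the ball of radius $r$ of $\Xc$. In case (a), take $r=\e^{7/4}$. By \eqref{eq.R},
$$
\|R(w)-R(\tilde w)\|_*\lesssim(\e^{1/2-\alpha}+\e^{-3/2}r)\,\|w-\tilde w\|_{\Xc}.
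$$
In case (b), take $r=\e^{9/4}$. Since $\int_{\{\sin\vp\ge\e\}}s^{-3}d\mu\lesssim1$, we have
$$
\|R(w)-R(\tilde w)\|_*\lesssim\e^{-2}r\,\|w-\tilde w\|_{\Xc}.
$$
In both cases, by Claims \ref{claim.inverse} and \ref{claim.error}, the map has Lipschitz constant $\lesssim\e^{1/4}$ and sends $0$ to an element of norm $o(r)$. The contraction principle applies.

\begin{claim}
The map \eqref{eq.X} associated with $S_w$ extends to an immersion of the closed $n$-ball with the properties stated in Theorem \ref{thm.main}.
\end{claim}

The hypersurface $S_w$ is parametrized by $S$, which is a graph over $D$. Setting $x=\rho\theta$, we identify $S_w\times\Sp^m$ with the complement of $\{x=0\}$ in the closed unit ball of $\R^d\times\R^{m+1}$. For small $|x|$,
$$
X(y,x)=\big(y,\ x\cos w,\ -|x|\sin w\,\Psi(x/|x|)\big).
$$
Fix $\e$. Since $w\in\Xc$, the Euclidean derivatives of order $j\le2$ of $X-(y,x,0)$ are bounded by a constant times $|x|^{3-j}$. Likewise, the local H\"older seminorms of its second derivatives are bounded by a constant times $|x|^{1-\alpha}$. Hence $X(y,0)=(y,0,0)$ extends $X$ to a $C^{2,\alpha}$ immersion of the closed ball.

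By Lemma \ref{lem.reduction} and continuity, this immersion is minimal and free boundary. Locally, after flattening the sphere by a M\"obius transformation, it is the graph of a solution of a quasilinear elliptic system with scalar principal part and homogeneous Neumann condition. By Schauder theory, it is smooth up to the boundary after a reparametrization.

On $\{\sin\vp\le\e\}$, the graph $S$ has bounded slope and $s\lesssim\e$, so this part has weighted volume $\lesssim\e^m$. On the rest, dominated convergence gives
$$
\lim_{\e\to0}|\Sp^m|\,\mu(S_w)=|\Sp^m|\int_0^\pi\sin^m\vp\,d\vp\int_C\rho^n=|N|.
$$
Together with Lemma \ref{lem.reduction}, this gives the volume.

Finally, let $m\ge2$ and let $\kappa$ be odd. For fixed $\sigma$, the tangent vectors of the curves traced by $S$ and $S_w$ in the $(t,\vp)$-plane differ by $o(1)$. As $p+q\ge1$, the function $t+\vp$ is strictly increasing along both curves. Away from $C$, the hypersurface $S_w$ is a graph. So $S_w$ is embedded.

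Suppose that two distinct points $(y,\rho,\vp,\theta)$ and $(y',\rho',\vp',\theta')$ of $S_w\times\Sp^m$ have the same image. Then $(y',\rho')=(y,\rho)$ and, by the properties of $\Psi$, $\theta'=\pm\theta$. Since $\Psi$ is odd and $-o(\e)\le\vp\le\pi+o(\e)$ on $S_w$, the only possibility, up to order, is $\theta'=-\theta$ and $\vp'=\vp+\pi$, with $\vp=o(\e)$. By Lemma \ref{lem.curve}(ii) and $|w|=o(\e)$, the point $(y,\rho)$ then lies strictly on the inner side of $C$ and $(y',\rho')$ strictly on the outer side. This is a contradiction. The image of $\{x=0\}$ is embedded and disjoint from the rest, so $X$ is an embedding. The proof of Theorem \ref{thm.main} is complete.

\section{Proof of Theorem \ref{thm.embedded}}

We check the hypotheses of Theorem \ref{thm.main} for two known families of hypersurfaces. In both, the profile is a rotationally symmetric $d$-ball. Thus, for each $\ell$, the Jacobi equation is an ordinary differential equation with a unique solution $u_\ell$, up to scale, which is regular at $y=0$. The degree $\ell$ is resonant exactly when $\p_\eta u_\ell=u_\ell$ on the boundary. We use two facts repeatedly.

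\begin{itemize}
\item The solution $u_0$ is the support function of $N$. It vanishes on the boundary, so its derivative there does not. Hence the degree zero is never resonant.
\item The solution $u_1$ comes from the translations of $\R^{m+2}$, and it is positive in both families. By Sturm comparison, $u_\ell>0$ for all $\ell\ge1$, and the logarithmic derivative of $u_\ell$ increases with $\ell$.
\end{itemize}
Consequently, no degree is resonant if
\begin{equation}\label{eq.criterion}
\p_\eta\log u_1<1<\p_\eta\log u_2\qquad\mbox{on }\p N.
\end{equation}

The first family consists of the critical catenoids, for which $d=1$ and $m=n-2$. Their Morse index was studied in \cite{SSTZ}. With $b=1/(n-1)$, the profile is a dilation of the curve
$$
\rho=\cosh^bx,\qquad y=b\int_0^x\cosh^{b-1}x'\,dx',\qquad|x|\le T.
$$
Here $T>0$ is the point where the increasing function $y(x)$ meets the decreasing function $\cosh^bx/\sinh x$. This hypersurface is admissible for every $n\ge3$.

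\begin{claim}\label{claim.catenoid}
For $n=3$ and $n=4$, no degree is resonant for the critical catenoid.
\end{claim}

We have $\rho\Delta\rho=n-1$ and $\rho^2\|A\|^2=n(n-1)\sech^2x$. So $\xi_\ell=u_\ell/\rho$ is the even solution of
$$
\xi''+(1+b)\tanh x\,\xi'+\big((1+b)\sech^2x+b-b^2\ell(\ell+m)\big)\xi=0,
$$
and \eqref{eq.criterion} reads $\xi_1'(T)<0<\xi_2'(T)$. Direct substitution gives
$$
\xi_1=\cosh^{-1-b}x,\qquad \xi_2=\cosh^bx\;H(\tanh^2x),\qquad H(z)={}_2F_1\Big(-\tfrac12-b,\tfrac{1-b}2;\tfrac12;z\Big).
$$
Thus $\xi_1'(T)<0$, and $\xi_2'(T)$ has the sign of $F(\tanh^2T)$, where
$$
F(z)=H(z)+2(n-1)(1-z)H'(z).
$$

If $n=3$, then $H=1-z/2$ and $F=(3z-2)/2$. At the point where $\tanh^2x=2/3$, we have $y<x/2<0.6$ and $\cosh^{1/2}x/\sinh x=3^{1/4}/\sqrt2>0.9$. Hence $\tanh^2T>2/3$, as required.

If $n=4$, then $H=1-\sum_{j\ge1}c_jz^j$ and
$$
F=-\frac73+\sum_{j\ge1}\frac{5j+\frac76}{j+\frac12}\,c_jz^j,\qquad c_1=\frac59,\qquad c_{j+1}=\frac{(j-\frac56)(j+\frac13)}{(j+\frac12)(j+1)}\,c_j .
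$$
All terms of the sum are positive. At $z=0.908$, the first ten are at least
$$
2.0738,\ .1515,\ .0516,\ .0246,\ .0137,\ .0085,\ .0055,\ .0038,\ .0027,\ .0019,
$$
and these add up to more than $7/3$. So $F>0$ on $[0.908,1)$. At the point where $\sech^2x=\omega:=0.092$, we have
$$
y=\frac16\int_\omega^1u^{-2/3}(1-u)^{-1/2}du\le\frac16\,\mathrm{B}\Big(\frac13,\frac12\Big)-\omega^{1/3}\Big(\frac12+\frac\omega{16}\Big)<0.4730,
$$
because $\mathrm{B}(1/3,1/2)<4.2066$ and $\omega^{1/3}>0.4514$. At the same point,
$$
\cosh^{1/3}x/\sinh x=\omega^{1/3}(1-\omega)^{-1/2}>0.4735.
$$
Hence $\tanh^2T>0.908$, and the claim follows.

\medskip

The second family is due to Freidin, Gulian and McGrath \cite{FGM}, following Alencar \cite{Alencar}. We recall its construction in the course of the proof.

\begin{claim}\label{claim.FGM}
If $d\ge2$ and $n=d+m+1\le6$, there is an admissible hypersurface for which no degree is resonant.
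\end{claim}

An $O(d)\times O(m+2)$-invariant hypersurface corresponds to a curve $(|y|,\rho)=r(\cos\psi,\sin\psi)$. If $(\cos\beta,\sin\beta)$ is its unit tangent, minimality means that the derivative of $\beta$ with respect to arclength is
$$
(m+1)\frac{\cos\beta}{\rho}-(d-1)\frac{\sin\beta}{|y|}.
$$
Take the regular solution which leaves $(0,1)$ with $\beta=0$. The equation shows that $0<\beta<\pi/2$ afterwards. Thus $|y|$ and $\rho$ increase, $r\to\infty$, and $u_1=\cos\beta>0$. Put $\delta=\beta-\psi$ and $E(\psi)=(m+1)\log\sin\psi+(d-1)\log\cos\psi$. With dots denoting derivatives in $\log r$, we have
$$
\dot\psi=\tan\delta,\qquad\dot\delta=E'(\psi)-n\tan\delta,\qquad(E+\log\cos\delta)\,\dot{}=n\tan^2\delta .
$$
Therefore $(\psi,\delta)$ converges to the unique equilibrium, which represents a minimal cone. There $E''=-2(n-1)$, so the eigenvalues of the linearization solve $\lambda^2+n\lambda+2(n-1)=0$. They are not real for $n\le6$. Hence $\delta$ vanishes along a sequence $r_i\to\infty$. The part $\{r\le r_i\}$, scaled into the unit ball, is an admissible hypersurface $N_i$.

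Let $\lambda_\ell=\dot u_\ell/u_\ell$, so that \eqref{eq.criterion} for $N_i$ reads $\lambda_1(r_i)<1<\lambda_2(r_i)$. Since $\dot\beta\to0$, we have $\lambda_1\to0$. On the cone, $r^2\|A\|^2=n-1$ and $\rho^2=(m+1)r^2/(n-1)$. So $\lambda_2$ solves a Riccati equation whose coefficients converge to those of
$$
\dot\lambda=-\lambda^2-(n-2)\lambda+(n-1)\frac{m+3}{m+1}.
$$
The right hand side has one negative root and one root greater than $1$. As $\lambda_2>\lambda_1$, the function $\lambda_2$ converges to the positive root. Thus \eqref{eq.criterion} holds for all large $i$, and the claim is proved.

\medskip

We now apply Theorem \ref{thm.main}, with $\kappa$ large and odd, to the following hypersurfaces:
\begin{enumerate}
\item If $n=4$, the critical catenoid. Here $m=2$, and (a) holds by Claim \ref{claim.catenoid}.
\item If $n=5$ or $n=6$, the hypersurface of Claim \ref{claim.FGM} with $m=2$ and $d=n-3$.
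\item If $n\ge7$, the critical catenoid. Here $m=n-2\ge5$, and (b) holds.
\end{enumerate}
In each case $m\ge2$, so the resulting balls are embedded. Their volumes tend to infinity with $\kappa$.

\section{Proof of Theorem \ref{thm.codim2} and Corollary \ref{cor}}

Take $m=1$ and $d=n-2$. An admissible hypersurface $N$ satisfying (a) is provided by Claim \ref{claim.catenoid} for $n=3$ and by Claim \ref{claim.FGM} for $4\le n\le6$. The harmonics of any positive degree on $\Sp^1$ form a space of dimension two. Hence, for every large $\kappa$, Theorem \ref{thm.main} gives a free boundary minimal immersion of the closed $n$-ball into $\B^{n+2}$ with volume $(1+o(1))\kappa|N|$. This proves Theorem \ref{thm.codim2}.

For $n=1$, a free boundary geodesic is a diameter, and for $n=2$ uniqueness is Theorem \ref{thm.FS}. A free boundary immersion of the $n$-ball onto an equatorial ball is a covering map, hence a diffeomorphism, and so its volume is $|\B^n|$. Thus, for every $n\ge3$, the examples of large volume in Theorems \ref{thm.codim2} and \ref{thm.embedded} are not equatorial. This proves Corollary \ref{cor}.

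\end{document}
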